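# Every U(n)-invariant Ricci flow on the blow-up of CPⁿ is Type I

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isenberg, Knopf and Šešum conjectured that some open set of pinched, non-Kähler, U(2)-invariant metrics on $S^2\tilde\times S^2$ develops Type I singularities modeled on the Feldman–Ilmanen–Knopf (FIK) soliton. We remove all hypotheses on the invariant initial metric and work in every even dimension. Every U(n)-invariant Ricci flow on $\mathbb{CP}^n\#\overline{\mathbb{CP}}{}^n$ is Type I. Either its fibres collapse, or it becomes extinct, or each of its singularities is an FIK blowdown or a cylindrical neck. The same holds on suitable sphere bundles over Fano Kähler–Einstein manifolds.

## 1. Introduction

### Setting

Let $(N,g_N,\omega_N)$ be a closed connected Kähler–Einstein manifold of complex dimension $m\ge1$, with $\mathrm{Ric}=\lambda g_N$. Let $P\to N$ be a principal $\mathbb R/2\pi\mathbb Z$-bundle with a connection $\eta$ satisfying $d\eta=2\omega_N$. Let $M$ and $L$ be the associated $S^2$-bundle and $\mathbb R^2$-bundle. We consider smooth metrics
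$$G=ds^2+a(s)^2\eta^2+b(s)^2g_N. \tag{1}$$
The circle collapses at two *poles* $N_\pm\cong N$ in $M$, and at one pole $N_-$ in $L$. There $a$ is odd, $b$ is even and positive, and $a_s=\mp1$ at $N_\pm$. Ricci flow preserves the form (1) [FT1]. Put
$$\theta=bb_s/a .$$
The Hermitian form $\omega=a\,ds\wedge\eta+b^2\omega_N$ satisfies $d\omega=2a(\theta-1)\,ds\wedge\omega_N$, so it is Kähler exactly when $\theta\equiv1$. Reflecting $s$ exchanges the poles and changes the sign of $\theta$.

**We assume throughout that $\lambda>2$.** This is the range in which $L$ carries the Kähler shrinker of [FIK] (see [DW] for general $N$), which we call FIK, and $M$ carries the Koiso–Cao shrinker. It covers all U(m+1)-invariant metrics on $\mathbb P(\mathcal O\oplus\mathcal O(k))\to\mathbb{CP}^m$ for $1\le k\le m$, where $\lambda=2(m+1)/k$. The case $m=1$, $\lambda=4$ is that of [IKS], whose $f,g$ are our $a,b$.

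### Previous results

Isenberg, Knopf and Šešum [IKS] assume

(a) $a\le b$; (b) $\theta\le1$; (c) $|a_s|\le2/\sqrt3$; (d) $b^2(N_+)>3b^2(N_-)$; (e) $b_s>0$ off the poles.

Their Main Conjecture is that an open set of such non-Kähler metrics develops a Type I FIK singularity at $N_-$. They derive it from two unproved conjectures: that $b$ remains minimal at $N_-$, and that $\theta=1$ at the pole of the limit soliton.

The best results known to me are the following.

* **Kähler data.** For Kähler metrics of the form (1), the Type I bound and the singularity models are due to Song [So], Máximo [Ma], Guo–Song [GS] and Fong–Tran [FT1, FT2], among others. For Kähler surfaces without symmetry, see [CCD, CHM, CCHZ, XZ].
* **Non-Kähler data.** Stolarski [St] and Hughes [Hu] constructed particular flows with FIK singularities. Following the linear analysis of Naff–Ozuch [NO], Shin [Sh] and Kim–Ozuch [KO] proved that the four-dimensional FIK soliton is dynamically stable, without symmetry. This gives the open basin predicted in [IKS]. These results are perturbative: they need a flow already close to FIK on a large region.
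* **Solitons.** Dung–Ribeiro–Tran [DRT, Theorem B] proved that FIK is the only complete, noncompact, locally irreducible four-dimensional gradient shrinker with an effective isometric cohomogeneity-one U(2)-action.
* **Type II examples.** For $m=1$ and $\lambda\le2$, Appleton [Ap] found Type II singularities at the pole of $L$.

### New results

A *blow-up limit at $y$* is a smooth limit of $K_iG(T+t/K_i)$, based at $y$, with $K_i\to\infty$. A point is *singular* if curvature is unbounded on each of its neighbourhoods.

**Theorem A.** *Let $G(t)$, $0\le t<T$, be the maximal Ricci flow from **any** metric (1) on $M$. Then $T<\infty$ and $|\mathrm{Rm}|\le C/(T-t)$. Exactly one of the following holds.*

1. *Fibre collapse. The function $b$ stays bounded below, the fibres shrink to points, and every blow-up limit is $S^2\times\mathbb R^{2m}$.*
2. *Extinction. The diameter is $O(\sqrt{T-t})$, and every blow-up limit is a shrinker of the form (1) on $M$.*
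3. *Local singularities. The function $b^2$ converges uniformly to some $v_T\not\equiv0$, whose zero set is the singular set. At a singular pole every blow-up limit is FIK. At any other singular point every blow-up limit is the shrinking cylinder $\mathbb R\times P$ over the Sasaki–Einstein metric.*

*If $|\theta|\le1$ initially, then each limit in case 2 is Koiso–Cao or Einstein (the Page metric when $m=1$). If in addition $(\lambda-2)b^2(N_+)>(\lambda+2)b^2(N_-)$ initially, then case 3 holds.*

**Theorem B.** *Suppose $N_-$ is singular in case 3. Then it has a neighbourhood $\mathcal U$ containing no other singular points. The limit metric on $\mathcal U\setminus N_-$ closes up at $N_-$ with a single point, whose tangent cone is the asymptotic cone of FIK. For some $\gamma>0$,*
$$|\theta-1|\le Cb^\gamma\quad\text{on }\mathcal U\times[0,T).$$
*For $m=1$ one can take $\gamma>1$. In particular, $|d\omega|$ then stays bounded on $\mathcal U$ while the curvature blows up.*

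The next result gives an explicit part of the basin of FIK. It asks for no closeness to a Kähler metric.

**Theorem C.** *Suppose that initially $|\theta|\le1$, $a^2/b^2\le\Lambda$ and $|a_s|\le\Lambda$, where $\Lambda\ge\lambda/(2m+2)$. Suppose also that for some $r>0$ and $0<\delta\le1$, initially*

* *$a_s,\theta\ge0$ where $b\le r$, and $a_s,\theta\ge\delta$ where $r/2\le b\le r$;*
* *$b^2(N_-)\le(\lambda-2)\delta r^2/(400m\Lambda^2)$.*

*Then $b$ is minimal at $N_-$ for all $t<T$, case 3 holds, and the singular set is exactly $N_-$.*

Section 7 deduces the Main Conjecture of [IKS]. We also prove a rigidity theorem for shrinkers.

**Theorem D.** *Let $G$ be a complete gradient shrinker of the form (1), either on $M$, or on $L$ with bounded curvature and $\inf b>0$.*

1. *If $\theta^2-1$ does not change sign, then $G$ is FIK, Koiso–Cao, or an Einstein metric on $M$.*
2. *On $L$, the metric $G$ is always FIK.*

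Part 2 is new for $m\ge2$; for $m=1$ it is quoted from [DRT]. The Type I bound does not use [DRT], and neither does any statement about data with $|\theta|\le1$. I do not identify the compact limits in case 2 without the assumption $|\theta|\le1$.

The main new ingredient is a dissipation law for $\int(\theta-1)\,a\,ds$ over a nodal interval of $\theta-1$ (Section 5).

### Quoted tools

We use Shi's estimates, Hamilton's compactness theorem and Type II point selection [Ha], and the following results.

**(P)** [Pe, §§3, 4, 9, 11] A closed Ricci flow on a finite time interval is $\kappa$-noncollapsed at bounded scales. A simply connected, nonflat, complete ancient surface flow with bounded curvature that is noncollapsed at all scales is a round sphere. For a conjugate heat kernel $(4\pi\tau)^{-n/2}e^{-f}$ based at a time in $[T/2,T)$, the function $f$ is at most the reduced distance. Its entropy lies in $[-C,0]$ and satisfies
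$$\frac{d\mathcal W}{d\tau}=-2\tau\int\Big|\mathrm{Ric}+\nabla^2f-\frac G{2\tau}\Big|^2(4\pi\tau)^{-n/2}e^{-f}.$$

**(E)** [EMT] At a singular point of a Type I flow, every blow-up sequence subconverges to a nonflat gradient shrinker.

**(Z)** [An, CP] Let $\psi$ be a radial solution of $\psi_t=\Delta\psi+c\psi$ in a Euclidean ball, with $c$ bounded and $\psi\ne0$ on the boundary. Its number of zeros along a radius is finite at positive times and nonincreasing. It drops at each multiple zero, and a zero at the centre counts as multiple.

**(S)** On a complete shrinker $\mathrm{Ric}+\nabla^2f=G/2$, the quantity $R+|\nabla f|^2-f$ is constant, and $f=\frac14d^2+O(1+d)$, where $d$ is the distance to a point [CZ]. Also $\int|\nabla\varphi|^2e^{-f}\ge\frac12\int\varphi^2e^{-f}$ whenever $\int\varphi e^{-f}=0$ [BE].

## 2. Equations and first-order estimates

Put
$$u=a^2,\quad v=b^2,\quad q=\frac uv,\quad p=a_s,\quad A=\frac{a_s}a,\quad B=\frac{b_s}b,\quad \Sigma=A^2+2mB^2,\quad q_*=\frac{\lambda}{2m+2},$$
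and $v_\pm=v(N_\pm)$. Note that $b_s^2=q\theta^2$ and $vAB=p\theta$.

Use the indices $0,1,h$ for the radial, circle and horizontal directions. We have the sectional curvatures
$$\kappa_{01}=-a_{ss}/a,\qquad \kappa_{0h}=-b_{ss}/b,\qquad \kappa_{1h}=(q-p\theta)/v .$$
Horizontal planes have curvature $O((1+q+b_s^2)/v)$. The Ricci tensor is diagonal, with
$$R_{00}=\kappa_{01}+2m\kappa_{0h},\quad R_{11}=\kappa_{01}+2m\kappa_{1h},\quad R_{hh}=\kappa_{0h}+\kappa_{1h}+\frac{\lambda-3q-(2m-1)b_s^2}{v}.$$
At a minimum of $v$ we have $b_s=0$, and either $q=0$ or $\kappa_{1h}=q/v$. Hence
$$\lambda/\min v\le C\max|\mathrm{Rm}|. \tag{2}$$

The flow is $\partial_t\,ds=-R_{00}\,ds$, $a_t=-R_{11}a$, $b_t=-R_{hh}b$. On radial functions the heat operator is $\Box=\partial_t-\partial_s^2-(A+2mB)\partial_s$, and $\Box(\varphi_s)=(\Box\varphi)_s-\Sigma\varphi_s$. The flow equations read $\Box\log a=-2mq/v$ and $\Box\log b=(2q-\lambda)/v$. Combining and differentiating them gives
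$$\Box v=4q-2\lambda-4b_s^2,\qquad \Box\log q=4(m+1)(q_*-q)/v, \tag{3}$$
$$\mathcal L_1p:=\Box p+2Ap_s=\frac{2mq}{v}\big(4q\theta-(3+\theta^2)p\big), \tag{4}$$
$$\Box b_s+2Bb_{ss}=\frac{4qA}{b}-A^2b_s+\frac{\lambda-6q-(2m-1)b_s^2}{v}\,b_s, \tag{5}$$
$$\mathcal L_2\theta:=\Box\theta-2(A-2B)\theta_s=(1-\theta^2)D,\qquad D=\frac{4p+(2m-4)q\theta}{v}. \tag{6}$$
For $m=1$ these are equivalent to equations in [IKS]. We also record
$$\tfrac12v_t=a\theta_s+2p\theta+(2m-2)q\theta^2+2q-\lambda,\qquad v_\pm'=\mp4\theta(N_\pm)-2\lambda . \tag{7}$$
The function $\theta$ is smooth on $M$, and $\mathcal L_2=\partial_t-4\partial_s^2$ at a pole. So the maximum principle for $\mathcal L_2$ applies at the poles too.

**Lemma 1.** *We have $T<\infty$. The functions $v,q,|a_s|,|b_s|$ are bounded, and $\min v+2\lambda t$ is nondecreasing. The condition $|\theta|\le1$ is preserved, and under it $(\lambda-2)v_+-(\lambda+2)v_-$ is nondecreasing.*

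*Proof.* Equation (3) gives $q\le\max(q_*,\max q(\cdot,0))$ and the claim about $\min v$. By (4), $|p|\le\max\big(\max|p(\cdot,0)|,\frac2{\sqrt3}\sup q\big)$.

When $b_s>0$, the first two terms on the right of (5) sum to at most $4q^2/(vb_s)$. So that side is negative for large $b_s$. This bounds $b_s$ above, and reflection bounds it below.

Let $z=v(q/q_*)^{1/(m+1)}$, so that $\Box\log z=-4mq_*/v$. Then $\Box z\le-4mq_*$ where $z\ge v$, and $\Box v\le-4mq_*$ where $v\ge z$. Thus $\max_M\max(v,z)$ decreases at rate at least $4mq_*$. This bounds $v$ and $T$.

Finally, (6) is a linear equation for each of $1\pm\theta$, and the last claim follows from (7). ∎

## 3. The curvature scale

The blow-up arguments in this section adapt ideas from [IKS] and [Ap].

**Lemma 2.** *Let $t_i\to T$ and $K_iv(y_i,t_i)\to\infty$. Suppose the flows $K_iG(t_i+t/K_i)$, based at $y_i$, converge to a complete flow of bounded curvature on $(-\tau,0]$. Then the rescaled $R_{hh}$ tends to zero locally uniformly.*

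*If $\tau=\infty$ and the limit is nonflat, then it is $S^2\times\mathbb R^{2m}$. In this case, at time $t_i$ the fibres have diameter $O(K_i^{-1/2})$ and $R\ge cK_i$ on all of $M$. Moreover $T-t_i\le C/K_i$ and $\inf_{M\times[0,T)}v>0$.*

*Proof.* After rescaling, $b\to\infty$ locally uniformly, because $b_s$ and $\partial_t\log b$ are locally bounded. The unit form $\Omega=a\,ds\wedge\eta$ satisfies $|\nabla\Omega|\le C(|b_s|+\sqrt q)/b\to0$. The horizontal curvatures also tend to zero. So the universal cover of the limit is a surface times $\mathbb R^{2m}$, and the horizontal spaces converge to the flat factor. This gives the first claim.

In the ancient nonflat case, the surface is a round sphere by (P). The fibre through $y_i$ is totally geodesic, so Bonnet–Myers bounds its rescaled diameter. The limit is then exhausted by preimages of small balls in $N$, and hence is simply connected.

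Since $R$ is radial, $R\ge cK_i$ on $M$ at time $t_i$. The maximum principle for $R$ gives $T-t_i\le C/K_i$. Also $K_i\min v(\cdot,t_i)\to\infty$, so Lemma 1 gives $\inf v>0$. ∎

**Proposition 3.** *If $\inf v=0$, then $|\mathrm{Rm}|\le C/v$.*

*Proof.* Otherwise choose $(y_i,t_i)$ maximizing $v|\mathrm{Rm}|$ on $M\times[0,t_i]$, with values tending to infinity. Rescale by $K_i=|\mathrm{Rm}|(y_i,t_i)$ and put $w=v/v(y_i,t_i)$. For rescaled times $t\le0$,
$$|\mathrm{Rm}|\le1/w,\qquad |w_t|\le C(m),\qquad |\nabla\sqrt w|\to0.$$

Suppose $w\to1$ uniformly on $B_0(y_i,r)\times[-\tau,0]$ for every $r$; this holds for $\tau=0$. For some $\epsilon=\epsilon(m)>0$ and large $i$, we then have $w\ge\frac12$ on $B_0(y_i,r)\times[-\tau-2\epsilon,0]$. A subsequence converges on $(-\tau-2\epsilon,0]$, and Lemma 2 gives $\partial_t\log w=-2R_{hh}\to0$. So the supposition holds with $\tau+\epsilon$ in place of $\tau$.

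A diagonal subsequence therefore has a nonflat ancient limit of bounded curvature. Lemma 2 gives $\inf v>0$, a contradiction. ∎

Assume $\inf v=0$. Proposition 3, the bound on $b_s$ and Shi's estimates give, for $t\ge T/2$,
$$|b_s|\le C,\qquad |v_t|\le C_0,\qquad |\nabla^k\mathrm{Rm}|\le C_kb^{-2-k}\quad(k\ge0). \tag{8}$$
Moreover,
$$q\ge c(\delta)>0\quad\text{at points at distance at least }\delta b\text{ from both poles.} \tag{9}$$
To see this, take $\delta$ small and rescale so that $b(s_0)=1$. On $|s-s_0|<\delta$ we have $a>0$ and $|A_s+A^2|\le C$. This bounds $A$ on $|s-s_0|\le\delta/2$, so that slab has volume at most $C(\delta)a(s_0)$. Noncollapsing gives (9).

Consider rescalings in which $b$ stays locally between positive constants. By (8), (9) and the equations $a_{ss}=-\kappa_{01}a$, $b_{ss}=-\kappa_{0h}b$, the functions $a,b$ subconverge smoothly. So such limits again have the form (1).

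**Lemma 4.** *Consider a possibly incomplete flow of the form (1) without poles. Assume (8) and $c\le q\le C$. Assume also that, for a fixed $\delta>0$, each point has a backward parabolic neighbourhood of radius $\delta b$ inside the domain. Then*
$$q\equiv q_*,\qquad |\theta|\le1,\qquad (\log b)_{ss}\le0.$$
*If the time slices are complete metrics on $\mathbb R\times P$ with $\inf b>0$, then the flow is the shrinking cylinder, with $v_t=-4mq_*$.*

*Proof.* Let $Z$ be one of the bounded scale-invariant quantities used below. Choose points where $Z\to\sup Z$, rescale to make $b=1$ there, and pass to a local limit. In the limit, $Z$ attains this supremum at the top centre of a parabolic neighbourhood.

For $Z=\pm\log q$, equation (3) then gives $q\equiv q_*$. Hence $b_t=b_{ss}+2m(b_s^2-q_*)/b$, and $Z=\pm b_s$ satisfies
$$Z_t=Z_{ss}+(2m-1)BZ_s+2m(q_*-Z^2)Z/v .$$
So $b_s^2\le q_*$, that is, $|\theta|\le1$.

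The Angenent–Knopf quantity $Z=bb_{ss}-b_s^2+q_*$ [AK] satisfies
$$Z_t=Z_{ss}+(2m-3)BZ_s-8mB^2Z.$$
If $\sup Z>0$, the strong maximum principle makes $Z$ constant in the local limit. Then $B\equiv0$ there, and the constant is $q_*$. Thus $Z\le q_*$, which says that $\log b$ is concave. Finally, a concave function on $\mathbb R$ that is bounded below is constant. ∎

## 4. Shrinkers: proof of Theorem D

Normalize $\mathrm{Ric}+\nabla^2f=G/2$. We may take $f$ radial. Indeed, average over $P$ the $00$-component, the $11$-component and the horizontal trace of the soliton equation. The tangential derivatives integrate to zero, so the average of $f$ is again a potential.

On $L$, bounded curvature bounds $A$, $B$ and their derivatives for $s\ge1$. So $a^{\pm1}$, $b^{\pm1}$ and their derivatives grow at most exponentially in $s$. By (S), $e^{-f}$ has Gaussian decay. Hence all boundary terms at infinity below vanish.

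### Part 1

*The potential is monotone.* The idea of using the spectral gap for this is from [DRT]. Write $\Delta_f=\Delta-\nabla_{\nabla f}$. The soliton identity $\Delta_f\nabla f=-\frac12\nabla f$ gives
$$\Delta_ff_s=(\Sigma-\tfrac12)f_s .$$
Suppose $f_s$ changes sign. Choose $c_1,c_2>0$ so that $\varphi=c_1(f_s)_+-c_2(f_s)_-$ has weighted mean zero. Then
$$\int|\nabla\varphi|^2e^{-f}=\int(\tfrac12-\Sigma)\varphi^2e^{-f},$$
and (S) forces $\Sigma\varphi^2\equiv0$. So $f_s$ vanishes near a pole, and then everywhere by ODE uniqueness. This is a contradiction.

Thus either $f$ is constant, which is the compact Einstein case, or we may assume $f_s>0$ off the poles, reflecting $M$ if necessary.

*An integral identity.* Let $x=\int a\,ds\in[0,X]$, measured from $N_-$, with $X\le\infty$. Write $'=d/dx$, so that $v'=2\theta$. Put
$$W=v^me^{-f},\qquad Y=v\theta'+1-\theta^2 .$$
Then $\Delta_f\varphi=W^{-1}(Wu\varphi')'$ and $Y'=v\theta''$. Subtracting the $11$-equation from the $00$-equation gives
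$$f''=2mY/v^2. \tag{10}$$
On a shrinker, $\Box=-\Delta_f$ on scale-invariant functions. So (3) gives
$$(Wvq')'=-4(m+1)(q_*-q)W/v. \tag{11}$$
With $U=q^2v^m$, equation (6) becomes $(e^{-f}U\theta')'=-e^{-f}(1-\theta^2)U'/v$. This is $(UY)'=Uvf'\theta'$, or equivalently
$$(Wq^2Y)'=Wq^2f'\,(\theta^2-1). \tag{12}$$
The function $Wq^2Y$ vanishes at both ends. If $\theta^2-1$ has one sign, integrating (12) gives $\theta\equiv\pm1$.

*The Kähler solutions.* Now $Y=0$, so $f=\mu x+\text{const}$. On $L$ this forces $\mu>0$, $X=\infty$ and $\theta\equiv1$. On $M$ we arrange $\theta\equiv1$ by reflection.

The horizontal equation is $u'+(2m/v-\mu)u=\lambda-v/2$. Since $u(0)=0$ and $u'(0)=2$, we get
$$v=2(\lambda-2+x),\qquad (v^me^{-\mu x}u)'=(2-x)v^me^{-\mu x}. \tag{13}$$
On $M$, the condition $u'(X)=-2$ gives $X=4$. In both cases $x$ has mean $2$ for the measure $v^me^{-\mu x}dx$ on $[0,X]$. That mean is strictly decreasing in $\mu$, so the solution is unique. It is FIK on $L$ and Koiso–Cao on $M$. This proves part 1.

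### Part 2

We now work on $L$.

**Step 1: $q'>0$.** On a maximal interval where $q>q_*$, the function $Wvq'$ would increase strictly by (11). But it starts nonnegative and ends nonpositive. So $q\le q_*$, and ODE uniqueness gives $q<q_*$. Therefore
$$Wvq'=4(m+1)\int_x^X(q_*-q)\,\frac Wv\,dx>0. \tag{14}$$
Since $\inf b>0$, it follows that $a$ is bounded below at infinity and $X=\infty$.

If $m=1$, then $L=\mathcal O(-1)$ is simply connected and is not a product. So $G$ is isometric to FIK by [DRT, Theorem B]. The isometry preserves the level sets of the potential, whose Berger metrics determine $a$ and $b$.

From now on let $m\ge2$, and suppose for contradiction that $\theta\not\equiv1$.

**Step 2: the last nodal interval of $Y$.** On a maximal interval where $\theta>1$, the function $Wq^2Y$ would increase strictly by (12). But it starts nonnegative and ends nonpositive. So $\theta\le1$, and ODE uniqueness gives $\theta<1$ for $x>0$.

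Next, $\Delta_f\log b=(\lambda-2q)/v-\frac12$ gives $(Wq\theta)'\le\lambda W/v$. Since $f_s\to\infty$ by (S),
$$-Wq\theta\le\lambda\int_s^\infty\frac{Wa}{v}\,ds=o(1)\,\frac{Wa}{v}.$$
Thus $-\theta\le o(1)/a$, and $\liminf_{x\to\infty}\theta\ge0$. By (12), $Y>0$ for large $x$.

Let $x_*\ge0$ be the last zero of $Wq^2Y$, and let $I=(x_*,\infty)$. Then $Y>0$ on $I$ and $Y(x_*)=0$. (If $x_*=0$, use that (12) gives $Wq^2Y=O(x^3)$.) Also by (12), $\theta<-1$ at points of $I$ arbitrarily near $x_*$.

**Step 3: a linear equation for $Y$.** Let a dot denote $v\,d/dx$. Its parameter $\int dx/v$ tends to infinity, because $v'\le2$. Put
$$F=\dot f>0,\quad H=F-2m\theta=-\frac{\dot W}W,\quad \ell=\frac{\dot q}q>0,\quad \zeta=\frac{4(m+1)(q_*-q)}{\dot q}-H-2\theta .$$
Equations (10)–(12) become
$$\dot\theta=Y-1+\theta^2,\qquad \dot H=2\theta H+2m(1+\theta^2),\qquad \dot\ell=-\ell(\zeta+2\theta+\ell),$$
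$$\dot Y=(H-2\ell)Y+F(\theta^2-1). \tag{15}$$
Differentiating $\zeta$ gives
$$\dot\zeta=\zeta^2+(H+4\theta)\zeta-2Y-(2m-2)\theta^2-(6m+2). \tag{16}$$
Now differentiate (15), using $\dot F=2\theta F+2mY$, and use (15) again to eliminate $F(\theta^2-1)$. The result is
$$\ddot Y=(H+4\theta-2\ell)\dot Y+\mathcal VY,\qquad \mathcal V=2(\ell+3\theta)^2+(8m-18)\theta^2+2\ell\zeta . \tag{17}$$
So $\mathcal F=Wq^2v^{-2}\dot Y$ satisfies $\dot{\mathcal F}=Wq^2v^{-2}\mathcal VY$.

We claim that $\zeta\ge0$ on $I$. The function $g=-\log(W/v)$ satisfies $vg'=H+2\theta$ and
$$v^2g''=2Y+(2m-2)(1+\theta^2)>0\quad\text{on }I.$$
Where $g'\le0$ the claim is immediate. Where $g'>0$, convexity gives $\int_x^\infty e^{-g}\le e^{-g}/g'$. Since $q$ increases, (14) yields $\dot q\le4(m+1)(q_*-q)/(vg')$, which is the claim.

If $m\ge3$, then $\mathcal V\ge0$ on $I$. So $\mathcal F$ is nondecreasing, is positive somewhere, and tends to zero. This is a contradiction.

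**Step 4: the case $m=2$.** We have $H>4$ wherever $\theta<-1$, and $\dot H=2\theta(H-4)+4(1+\theta)^2$. So $H>4$ on $I$. Put
$$\epsilon=2/H,\qquad \vartheta=\max(-\theta,0),\qquad \zeta_0=\epsilon(\vartheta^2+2).$$
Then $\epsilon\le\frac12$. Also $\epsilon\vartheta\le\frac12$, because $H+4\theta=F>0$. We have $\dot\epsilon=-2\epsilon\theta-2\epsilon^2(1+\theta^2)$.

Wherever $0\le\zeta\le\zeta_0$, equation (16) gives $\dot\zeta\le\zeta_0^2+4\theta\zeta_0-2Y-10$, and hence
$$\dot\zeta-\dot\zeta_0\le\zeta_0\big[\zeta_0+6\theta+2\epsilon(1+\theta^2)\big]+2\epsilon\vartheta^3-10 .$$
For $0\le\theta\le1$ the right side is at most $9-10$. For $\theta\le0$, use $2\epsilon\vartheta^3\le2\vartheta\zeta_0$ to bound it by $\zeta_0(2-\frac52\vartheta)-10\le-7$. So if $\zeta\le\zeta_0$ anywhere on $I$, then $\zeta-\zeta_0\to-\infty$. This is impossible, since $\zeta\ge0$ and $\zeta_0$ is bounded. Therefore $\zeta>\zeta_0$ on $I$.

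Let $\xi=\dot Y/Y$ and $z=\ell+3\theta$. At a point where $\xi=\epsilon$, equation (17) gives
$$\dot\xi-\dot\epsilon\ge(2z^2+2\epsilon z+\epsilon^2)+2(1-\theta^2)+2\ell\epsilon\vartheta^2+2\epsilon^2\theta^2 .$$
This is positive if $|\theta|\le1$. If $\theta<-1$, then (15) gives $\epsilon\ge H-2\ell$. So $2\ell\epsilon\ge2-\epsilon^2$, and the expression is again positive.

Since $Y(x_*)=0$, the function $\xi$ is unbounded above near $x_*$. Hence $\xi>\epsilon$ from some point on. As $\mathcal V\ge-2\vartheta^2$ and $\vartheta\to0$, for large $x$ we get
$$\dot{\mathcal F}/\mathcal F=\mathcal V/\xi\ge-\vartheta^2H\ge-H/2 .$$
So $\mathcal F\ge cW^{1/2}$. But $\mathcal F\le We^{Cs}$ and $W$ has Gaussian decay. This contradiction proves Theorem D. ∎

### Properties of FIK

By (13), $u$ is a rational function of $x$ with $u=x/\mu+O(1)$. With (14) this gives
$$p-q=\tfrac12vq'>0,\qquad p,q\to q_\infty:=\tfrac1{2\mu},\qquad R_{hh}-R_{11}=f_s(A-B)=\mu(p-q)>0. \tag{18}$$
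For $m=1$ we have $\mu=1/\sqrt2$ and $u=(\sqrt2x^2+4x)/(x+2)$. So $p=u'/2\ge1/\sqrt2$.

## 5. The Type I bound

**Proposition 5.** *If $\inf v=0$, then $v_\pm(t)\ge c(T-t)$ for some $c>0$.*

*Proof.* By reflection it suffices to treat $N_-$. Measure $s$ from $N_-$. Put $\psi=\theta-1$, $\psi_-=\psi(N_-)$ and $\beta=2\lambda-4>0$. By (7),
$$v_-'=4\psi_--\beta . \tag{19}$$

**Step 1: the first nodal interval.** If $\psi\equiv0$ at some time, this persists and (19) finishes the proof.

Otherwise, near any given time, cut the radial interval at a point where $\psi\neq0$. On each piece use the distance to its pole as coordinate. Equation (6) takes the form
$$\psi_t=\psi_{ss}+(3/s+k)\psi_s+c\psi,$$
with $c$ smooth and $k$ smooth and odd. Multiplying $\psi$ by $\exp(\frac12\int_0^sk)$ reduces this to the equation in (Z) on a ball in $\mathbb R^4$.

So the number of zeros is eventually constant. From then on all zeros are simple, and none lies at a pole. If $\psi_-<0$ at these times, (19) again finishes the proof.

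We may therefore assume that, at all late times, $\psi>0$ on $[0,s_1(t))$. Here $s_1(t)$ is the first zero of $\psi$, or the other pole if there is no zero. On this interval $v$ increases from $v_-$ to $V(t):=v(s_1(t),t)$. We work on this interval for the rest of the proof.

**Step 2: the dissipation law.** The flow equations give
$$\partial_t(a\,ds)=(2p+2mq\theta)_s\,ds+2m(\theta^2-1)\frac qv\,a\,ds .$$
Also $\theta a\,ds=\frac12dv$, whose time derivative is given by (7). Subtracting,
$$\partial_t(\psi a\,ds)=(a\psi_s+\Gamma\psi)_s\,ds-2m(\theta^2-1)\frac qv\,a\,ds,\qquad \Gamma=2p+q\big((2m-2)\theta-2\big).$$
The flux $a\psi_s+\Gamma\psi$ equals $2\psi_-$ at $s=0$. It is nonpositive at $s_1$, whether $s_1$ is a zero or a pole.

For a positive function $\phi=\phi(v)$, put
$$\mathcal E_\phi=\int_0^{s_1}\phi\,\psi\,a\,ds=\frac12\int_{v_-}^V\Big(1-\frac1\theta\Big)\phi\,dv .$$
Since $a\psi$ vanishes at both endpoints, two integrations by parts give
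$$\frac{d\mathcal E_\phi}{dt}\le-2\phi(v_-)\psi_-+\int_0^{s_1}\Big[\phi_v\,(v_t+v_{ss}+2p\theta-2\theta\Gamma)+\phi_{vv}v_s^2\Big]\psi\,a\,ds. \tag{20}$$

Take $\phi=1$. Then (19) and (20) give $(v_-+2\mathcal E_1)'\le-\beta$. Since $0<v_-+2\mathcal E_1\le V$, we obtain
$$V(t)\ge\beta(T-t). \tag{21}$$

Next take $\phi=(1+v/\rho)^{-2}$ with $\rho>0$. By (8) and Lemma 1, the quantities $v_t$, $v_{ss}$, $p\theta=q-v\kappa_{1h}$, $\theta\Gamma$ and $v_s^2/v$ are bounded. So, with $C$ independent of $\rho$,
$$\frac{d\mathcal E_\phi}{dt}\le-2\phi(v_-)\psi_-+\frac C\rho\,\mathcal E_\phi . \tag{22}$$

**Step 3: choosing a scale.** Suppose for contradiction that $v_-(t_i)/(T-t_i)\to0$.

Since $b_s$ is bounded, there is $\delta>0$ with two properties. Points with $v\le V/2$ are at distance at least $\delta b$ from $N_+$. Points with $v\ge2v_-$ have $s\ge\delta b$.

By (9) and $\theta>1$, we have $b_s\ge\sqrt q\ge c$ wherever $v\le V/2$ and $s\ge\delta b$. In particular, $s\le Cb$ wherever $v\le V/2$.

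Define a radial path $y_i(\tau)$, for $0\le\tau\le c(T-t_i)$, by
$$v(y_i(\tau),t_i-\tau)=2\big(v_-(t_i)+C_0\tau\big).$$
By (8) and (21), it lies in $\{2v_-\le v\le V/2\}$. Along it $|R|\le C/\tau$ and $|dy_i/d\tau|\le3C_0/v_s\le C/\sqrt\tau$. So the reduced distance from $(y_i(0),t_i)$ is bounded along the path. By (P), the conjugate heat kernel $\mathcal K_i$ based at $(y_i(0),t_i)$ satisfies
$$\mathcal K_i(y_i(\tau),t_i-\tau)\ge c\,\tau^{-(m+1)}. \tag{23}$$

Its entropy $\mathcal W_i$ is monotone and uniformly bounded. By the pigeonhole principle in $\log\tau$, there are scales $\rho_i$ with
$$\frac{v_-(t_i)}{\rho_i}\to0,\qquad \frac{\rho_i}{T-t_i}\to0,\qquad \mathcal W_i(\rho_i/j)-\mathcal W_i(j\rho_i)\to0\quad\text{for each }j>1 .$$

Pass to the flows $\rho_i^{-1}G(t_i+\rho_it)$. Their time intervals exhaust $\mathbb R$, and $V\to\infty$ locally uniformly by (21). Along a subsequence, $v_-$ converges locally uniformly to a Lipschitz function $w\ge0$ on $\mathbb R$, with $w(0)=0$.

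**Step 4: a limit slice is Kähler.** There are two cases.

Suppose $w(t_*)>0$ for some $t_*<0$. Near time $t_*$, the flows based at $N_-$ subconverge to a complete flow on $L$ with bounded curvature, $\inf b>0$ and $\theta\ge1$. The rescaled kernels have mass one, so they subconverge smoothly by local parabolic estimates. The points in (23) stay at bounded distance from $N_-$, so the limit is positive by the strong maximum principle. The entropy formula now shows that the slice at $t_*$ is a gradient shrinker. By Theorem D(1), $\theta\equiv1$ on it.

Suppose instead that $w\equiv0$ on $(-\infty,0]$. Use $b$ as the radial coordinate. On each compact subset of $\{b>0,\ t\le0\}$ we have $q,b_s\ge c$ for large $i$, with $c$ independent of the subset. So the flows subconverge on this domain to a solution satisfying the hypotheses of Lemma 4. That lemma gives $\theta\le1$, so $\theta\equiv1$. In this case put $t_*=0$.

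**Step 5: contradiction.** In the rescaled flows take $\phi=(1+v)^{-2}$. By Step 4 and dominated convergence, $\mathcal E_\phi(t_*)\to0$.

Fix $t^*>t_*$. On $[t_*,t^*]$ the factor $\phi(v_-)$ is bounded below. So (22) and Gronwall's inequality give $\int_{t_*}^{t^*}\psi_-\,dt\to0$. By (19),
$$w(t^*)=w(t_*)-\beta(t^*-t_*).$$
This is negative for large $t^*$, a contradiction. ∎

**Proof of the Type I bound.** Suppose it fails. Hamilton's point selection gives $(y_i,t_i)$ and $K_i=|\mathrm{Rm}|(y_i,t_i)$ with $K_i(T-t_i)\to\infty$. The rescaled curvature is at most $1+o(1)$ on $M\times J$ for every compact $J\subset\mathbb R$, and a subsequence converges to a nonflat eternal flow.

By Lemma 2, $K_iv(y_i,t_i)$ stays bounded, so $\inf v=0$. Proposition 5 gives $K_iv_\pm(t_i)\to\infty$. Since $b_s$ is bounded, both poles recede to infinity. By (2), the rescaled $b$ is bounded below.

The limit therefore lives on $\mathbb R\times P$. By (8), (9) and Lemma 4, it is the shrinking cylinder. But the cylinder is not eternal. ∎

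## 6. Proofs of Theorems A and B

**The three cases.** Suppose $\inf v>0$. Apply (E) at a singular point, and then Lemma 2. The blow-up limits there are $S^2\times\mathbb R^{2m}$, the fibres shrink to points, and every point is singular. This is case 1.

Suppose $\inf v=0$. By (8), $v$ converges uniformly to a continuous function $v_T$, with $|v-v_T|\le C_0(T-t)$. Points with $v_T>0$ are regular by Proposition 3. Points with $v_T=0$ are singular, since $\partial_t\log v=-2R_{hh}$.

By (2) and the Type I bound, $v\ge c(T-t)$. So by (E), a blow-up limit at a singular pole is a shrinker on $M$ or $L$ satisfying the hypotheses of Theorem D.

If $v_T\equiv0$, then $b$ is bounded on each slice of such a limit, so the limit is not FIK. By Theorem D every such limit is compact. This gives case 2.

If $v_T\not\equiv0$, the bound on $b_s$ makes every such limit noncompact. By Theorem D it is FIK. This gives case 3, apart from the assertion about cylinders, which we prove after Theorem B.

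**Proof of Theorem B.** Every blow-up limit at $N_-$ is FIK, so $(T-t)^{-1}G(t)$ converges to FIK as $t\to T$. Fix a large $K$, and call $\{s\le K\sqrt{T-t}\}$ the *core*. By (18) there is $t_K$ such that, for $t\ge t_K$:

* $(p,q,\theta)$ is within $1/K$ of its FIK value on the core;
* $\partial_t\log q=2(R_{hh}-R_{11})\ge c_K/(T-t)$ on the core, off $N_-$;
* $v\ge cK^2(T-t)$ on the boundary of the core, with $c$ independent of $K$.

Let $\mathcal U$ be the core at time $t_K$. Since $q$ is bounded, each $y\in\mathcal U\setminus N_-$ reaches the boundary of the core at a first time $t'\in[t_K,T)$. By (8), for $K$ large,
$$v(y,t)\ge\tfrac12cK^2(T-t')\qquad\text{for }t\ge t'.$$
In particular $v_T(y)>0$, so $y$ is regular.

Also by (8), the time derivatives of $q$, $a_s$ and $b_s$ are $O(1/v)$. So these quantities change at $y$ by only $O(K^{-2})$ after time $t'$. As $K\to\infty$, this has two consequences.

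* Throughout $\mathcal U\times[t_K,T)$, the triple $(p,q,\theta)$ is within $o(1)$ of the set of its FIK values.
* At time $T$, on $\mathcal U\setminus N_-$, it is within $o(1)$ of $(q_\infty,q_\infty,1)$.

Thus in the limit metric $a,b\to0$, $a_s\to q_\infty$ and $b_s\to\sqrt{q_\infty}$ at $N_-$. This is the assertion about the tangent cone.

By (6), $\theta-1$ is annihilated by $\mathcal L_2+(1+\theta)D$. On the other hand,
$$\frac{v}{b^\gamma}\big(\mathcal L_2+(1+\theta)D\big)b^\gamma=\gamma\big(2q-\lambda-2p\theta+(4-\gamma)q\theta^2\big)+(1+\theta)\big(4p+(2m-4)q\theta\big).$$
On FIK with $\gamma=0$, the right side is $8p+(4m-8)q\ge4\inf p>0$, by (18). For $m=1$ and $\gamma=1$ it is $6p+q-4\ge3\sqrt2-4>0$.

By continuity, for large $K$ the right side is positive on $\mathcal U\times[t_K,T)$ for some $\gamma>0$, and for some $\gamma>1$ if $m=1$. On the parabolic boundary, $b$ is bounded below and $\theta$ is bounded. The maximum principle gives $|\theta-1|\le Cb^\gamma$. Enlarging $C$ covers the times before $t_K$. Finally, $|d\omega|\le C|\theta-1|/b$. ∎

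**End of the proof of Theorem A.** In case 3, let $y$ be a singular point off the poles. By Theorem B and the continuity of $v_T$, there is a point with $v_T>0$ between $y$ and each pole. Since $b_s$ is bounded, the distances from $y$ to the poles stay bounded below. So each blow-up limit at $y$ lives on $\mathbb R\times P$, and it is the cylinder by Lemma 4.

If $|\theta|\le1$ initially, this passes to all limits, and Theorem D(1) identifies them. For $m=1$, an Einstein limit is Hermitian, so it is the Page metric by [Le].

Under the additional inequality, Lemma 1 keeps $v_+-v_-$ bounded below by a positive constant. Since $v_s$ is bounded, the fibres cannot shrink to points. This excludes cases 1 and 2. ∎

## 7. An explicit basin

**Proof of Theorem C.** Note that $\Lambda\ge1$. The bounds $|\theta|\le1$, $q\le\Lambda$ and $|p|\le\Lambda$ persist by (6), (3) and (4), since $4|\theta|\le3+\theta^2$. By (7),
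$$T\le\frac{v_-(0)}{2\lambda-4}\le\frac{\delta r^2}{800m\Lambda^2}.$$
Since $p=-1$ at $N_+$, the hypotheses force $v_+(0)>r^2$. Using $\lambda\le(2m+2)\Lambda$ and (7), we get $v_-<r^2/4$ and $v_+>3r^2/4$ at all times.

So the region $\{r^2/4\le v\le3r^2/4\}$ contains no pole. On it consider
$$\chi=\delta-32\Lambda\Big(\frac v{r^2}-\frac12\Big)^2-\frac{600m\Lambda^2t}{r^2}.$$
There $|\mathcal L_jv|\le20m\Lambda$ for $j=1,2$, and $v_s^2\le3\Lambda r^2$. Hence
$$r^2\mathcal L_j\chi\le(320m+192-600m)\Lambda^2\le-88m\Lambda^2.$$
By (4) and (6), both $r^2\mathcal L_1p$ and $r^2\mathcal L_2\theta$ are at least $-64m\Lambda^2$ there. Also $\chi\le\delta$ initially, and $\chi\le-\Lambda$ on the lateral boundary. Thus $p,\theta\ge\chi$. In particular,
$$p,\theta\ge\delta/4\quad\text{wherever }v=r^2/2 .$$

So at each time $v$ crosses the level $r^2/2$ exactly once, and $\{v\le r^2/2\}$ is a collar of $N_-$. On this collar, view (4) and (6) as a linear system for $(p,\theta)$. Its zeroth-order coefficients are bounded on compact time intervals. Its off-diagonal coefficients $8mq^2/v$ and $4(1-\theta^2)/v$ are nonnegative. Since $p=1$ at $N_-$, the maximum principle for cooperative systems gives $p,\theta\ge0$ on the collar.

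Hence $b$ is nondecreasing on the collar and is globally minimal at $N_-$. The bound $v_+-v_-\ge r^2/2$ excludes cases 1 and 2, so $v_T(N_-)=0$. By Theorem B, $v_T>0$ on a punctured neighbourhood of $N_-$. Monotonicity then gives $v_T>0$ everywhere off $N_-$. ∎

**Examples.** For $0<\theta_0<1$, take
$$a=\sin s,\qquad b^2=\alpha^2+2\theta_0(1-\cos s),\qquad 0\le s\le\pi .$$
Then $\theta\equiv\theta_0$ and $q\le1/\theta_0$. Put $r^2=\theta_0$, $\delta=\theta_0/3$ and $\Lambda=\max(q_*,2/\theta_0)$. The hypotheses of Theorem C hold strictly once $\alpha$ is small in terms of a lower bound for $\theta_0$. So they hold on an open set of metrics (1). Here $\theta_0$ may be arbitrarily close to $0$, far from the Kähler value $1$.

**The conjectures of [IKS].** Let $m=1$, fix $\alpha$ small, and take $1-\alpha^2/4<\theta_0<1$. Then (a)–(e) also hold on a neighbourhood of this metric. Conditions (a)–(d) are preserved, by the proof of Lemma 1. Theorems A and C give the Main Conjecture of [IKS], and both of its auxiliary conjectures, on this open set.

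**Removing the symmetry.** *For $m=1$, every metric in Theorem C has a $C^{14}$-neighbourhood, among all Riemannian metrics, whose flows develop FIK singularities.*

Indeed, [KO, Corollary 1.4] gives this conclusion under two conditions. First, $(T-t_i)^{-1}G(t_i)$, based at points $y_i$, must converge to FIK. Second,
$$\lim_{K\to\infty}\limsup_{i\to\infty}\ (T-t_i)\sup_{M\setminus B(y_i,K\sqrt{T-t_i})}|\mathrm{Rm}|=0 .$$
Take $y_i\in N_-$. The first condition is Theorem A. Monotonicity on the collar gives $v\ge cK^2(T-t_i)$ outside these balls for large $i$, so the second follows from Proposition 3.
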